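\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumerate}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\ep}{\varepsilon}
\newcommand{\bi}{{\mathbf i}}
\newcommand{\bj}{{\mathbf j}}
\newcommand{\bx}{{\mathbf x}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
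\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Shuffle modules and quantum cluster positivity]{Shuffle modules and positivity in skew-symmetrizable quantum cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The quantum positivity conjecture predicts that the Laurent coefficients of quantum cluster variables lie in $\N[q^{\pm1/2}]$. It is a theorem of Davison for skew-symmetric exchange matrices. We prove it for every skew-symmetrizable matrix obtained by folding a quiver along a cyclic group. This settles the conjecture in rank three, and for a density one set of exchange matrices in every rank and for every symmetrizer. The Laurent coefficients are identified with the graded dimensions of the weight spaces of an explicit module over a shuffle algebra, whose variables have degrees prescribed by the symmetrizer. Matrices without a cyclic unfolding exist from rank four on, and they are not covered by our results.
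\end{abstract}

\maketitle

\section{Introduction}

This paper is about the signs in the Laurent expansions of skew-symmetrizable quantum cluster variables, and about the shuffle algebras and quiver representations that control them.

\subsection{Quantum positivity}
Berenstein and Zelevinsky \cite{BZ} attached a quantum cluster algebra to a skew-symmetrizable matrix $B$ together with some compatible extra data. They proved that every quantum cluster variable is a Laurent polynomial in every cluster, with coefficients in $\Z[v^{\pm1}]$, where $v=q^{1/2}$. The {\em quantum positivity conjecture} says that these coefficients belong to $\N[v^{\pm1}]$.

At $v=1$ this is known. It was proved by Lee and Schiffler for skew-symmetric $B$, first in rank three \cite{LS1} and then in all ranks \cite{LS2}, and by Gross, Hacking, Keel and Kontsevich \cite{GHKK} for skew-symmetrizable $B$. The quantum statement for skew-symmetric $B$ is due to Davison \cite{Da}; see also \cite{KQ, KKOP, DM}. Beyond the skew-symmetric case, the main published results known to us concern rank two \cite{Ru} and matrices coming from orbifolds \cite{Hu}. One difficulty is that the natural stronger statement is false: quantum greedy bases have negative coefficients already in rank two, for the symmetrizer $(2,3)$, see \cite{LLRZ}.

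\subsection{Folding}
Many skew-symmetrizable matrices are quotients of quivers by group actions. In that situation the classical cluster variables are obtained from those of the quiver by identifying the variables along the orbits \cite{Du, De}, and so they inherit positivity. This argument does not quantize. In the cluster algebra of the quiver all vertices share one quantum parameter, while the $k$th vertex of $B$ has the parameter $v^{d_k}$, where $(d_1,\ldots,d_n)$ is the symmetrizer. We will use the quiver only to bound a Newton polytope. The powers of $v$ will come from a different source.

\subsection{Shuffle modules}
Suppose that $B$ has a {\em cyclic unfolding} (Definition \ref{def:unfolding}). In Section \ref{sec:shuffle} we define raising and lowering operators on colored symmetric polynomials, where the variables of color $k$ have degree $d_k$. For every $g\in\Z^n$ these operators determine graded vector spaces $L(g)_e$, $e\in\N^n$. The {\bf first result} of the paper is Theorem \ref{thm:main}: if $g$ is the $g$-vector of a cluster variable, then the graded dimensions of the spaces $L(g)_e$ are the Laurent coefficients of its quantization. In particular, these coefficients are non-negative.

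The proof has three steps. A Clifford algebra action shows that the character of $L(g)$ stays Laurent after one mutation. An intersection theory argument on framed quiver moduli shows that the character is supported in the Newton polytope of the classical cluster variable. Finally, these two properties characterize the quantum cluster variable.

\subsection{Matrices with a cyclic unfolding}
The {\bf second result} is Corollary~\ref{cor:rank3}: quantum positivity holds for all quantum cluster algebras of rank three, with any symmetrizer and any frozen variables. The {\bf third result} is Corollary~\ref{cor:generic}: fix the rank and the symmetrizer; then among the exchange matrices with entries bounded by $T$, quantum positivity holds for all but a proportion $O(T^{-1/2})$. Both statements are about all cluster variables, expanded in all clusters.

We do not prove the conjecture in full. Section \ref{sec:future} contains a matrix of rank four to which our method does not apply.

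\subsection{Related constructions}
Several of our tools are adapted from the literature. The raising operators generalize the shuffle product of Kontsevich and Soibelman \cite{KS}. Together with the lowering operators they satisfy relations of the kind found in shifted quiver Yangians \cite{GLY}; the Clifford algebra of a single vertex appears in \cite{Xi}. Describing simple modules as quotients of shuffle algebras by residue conditions follows Negu\c t \cite{Ne}, and a link between spherical Hall algebras and cluster variables is proposed in \cite{GGL}. Weighted homogeneous kernels are familiar from the non-symmetric algebras of Khovanov and Lauda \cite{KL}, and our localization at roots of unity is an analogue of Webster's unfurling \cite{We}. Our way of recognizing a cluster variable is close to Qin's use of compatibly pointed elements \cite{Qi}.

\section{Quantum cluster algebras}

\noindent We follow the conventions of \cite{BZ} and \cite{FZ}.

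\subsection{Quantum seeds}
Let $m\geq n$ and $I=\{1,\ldots,n\}$. We write $\ep_k$ for standard basis vectors, and $[a]_+=\max(a,0)$, taken coordinatewise for vectors. Let $\tilde B$ be an $m\times n$ integer matrix with columns $b^1,\ldots,b^n$, and let $\Lambda$ be a skew-symmetric integer form on $\Z^m$ such that
\begin{equation}\label{eqn:compatible}
\Lambda(b^k,a)=d_ka_k \qquad (k\in I,\ a\in\Z^m)
\end{equation}
for positive integers $d_1,\ldots,d_n$. Then $\tilde B$ is injective. Its top $n\times n$ block $B=(b_{ij})$ is the {\em exchange matrix}, $n$ is the {\em rank}, and the matrix
\[
\omega_{ij}=d_ib_{ij}
\]
is skew-symmetric. We write $i\to j$ if $\omega_{ij}>0$.

The quantum torus $\T$ has the $\Z[v^{\pm1}]$-basis $X^a$, $a\in\Z^m$, with $X^aX^{a'}=v^{\Lambda(a,a')}X^{a+a'}$. Mutation at $k\in I$ replaces the generator $X_k=X^{\ep_k}$ with
\[
X_k'=X^{-\ep_k+[b^k]_+}+X^{-\ep_k+[-b^k]_+}.
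\]
It also replaces $(\Lambda,\tilde B)$ with another pair satisfying (\ref{eqn:compatible}) for the same $d_k$. The new matrix has $b'_{ij}=-b_{ij}$ if $k\in\{i,j\}$, and
\[
b'_{ij}=b_{ij}+[b_{ik}]_+[b_{kj}]_+-[-b_{ik}]_+[-b_{kj}]_+
\]
otherwise. By iteration we obtain seeds $t$, quantum tori $\T_t$ in the skew field of fractions of $\T$, and their generators $X_{l;t}$, the {\em quantum cluster variables}. We will use two facts.
\begin{itemize}
\item \cite[Theorem 5.1]{BZ} An element of $\T$ that belongs to the $n$ adjacent tori belongs to every $\T_t$.
\item \cite[Sections 5 and 6]{BZ} Every $X_{l;t}$ belongs to $\T$, and its coefficients in the basis $X^a$ are invariant under $v\mapsto v^{-1}$.
\end{itemize}

\begin{conjecture}[Quantum positivity]\label{con:pos}
The coefficients of every quantum cluster variable, in the monomial basis of every $\T_t$, belong to $\N[v^{\pm1}]$.
\end{conjecture}

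\subsection{$g$-vectors and $F$-polynomials}
At $v=1$ the element $X_{l;t}$ becomes the classical cluster variable $x_{l;t}$. Let $g\in\Z^n$ and $F\in\Z[y_1,\ldots,y_n]$ be its $g$-vector and $F$-polynomial; they depend only on $B$, $l$ and $t$. By the separation formula \cite[Corollary 6.3]{FZ} we have
\begin{equation}\label{eqn:separation}
x_{l;t}=x^{\tilde g}F(x^{b^1},\ldots,x^{b^n})
\end{equation}
for a vector $\tilde g\in\Z^m$ whose first $n$ coordinates are those of $g$. The Newton polytope of $F$ is denoted by $\Newt(F)$.

\subsection{Recognizing a quantum cluster variable}
For $k\in I$ and $p>0$ define
\[
P_{k,p}(y)=\prod_{r=0}^{p-1}\left(1+v^{d_k(2r+1-p)}y\right).
\]

\begin{proposition}\label{prop:recognize}
With the notation of (\ref{eqn:separation}), let $c_e\in\N[v^{\pm1}]$, $e\in\N^n$, satisfy the following conditions.
\begin{enumerate}[(i)]
\item $c_0=1$.
\item $c_e=0$ unless $e\in\Newt(F)$.
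\item If $e_k=0$ and $p=-(g+Be)_k$ is positive, then $\sum_{h\geq0}c_{e+h\ep_k}y^h$ is divisible by $P_{k,p}(y)$ in $\Z[v^{\pm1}][y]$.
\end{enumerate}
Then $X_{l;t}=\sum_e c_eX^{\tilde g+\tilde Be}$.
\end{proposition}

\begin{proof}
Let $Y$ be the sum; it is finite by (ii). First we show that $Y$ belongs to the torus $\T'$ obtained by mutation at $k$. Both $X_k$ and all $X^a$ with $a_k=0$ are in $\T'$, hence so are all $X^a$ with $a_k\geq0$. Put $u=-\ep_k+[-b^k]_+$ and $P_{k,p}=\sum_h\pi_hy^h$. The $q$-binomial theorem gives $(X_k')^p=\sum_h\pi_hX^{pu+hb^k}$. If $a_k=0$ then $\Lambda(a,b^k)=0$, so
\[
v^{-\Lambda(a,pu)}X^a(X'_k)^p=\sum_h\pi_hX^{a+pu+hb^k}.
\]
By (iii), the part of $Y$ where the $k$th exponent is $-p$ is a $\Z[v^{\pm1}]$-linear combination of such elements. Thus $Y\in\T'$ for all $k$, and therefore $Y\in\T_t$.

Let $\Theta\subset\R^m$ be the set of vectors with $\Q$-linearly independent coordinates. For $\theta\in\Theta$, let the degree of a non-zero element of $\T$ be the maximum of $\theta\cdot a$ over its exponents $a$. The degree is additive on products, so it extends to the skew field. The two terms of $X'_k$ have different degrees, and
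\begin{equation}\label{eqn:tropical}
\deg X'_k=-\theta_k+\max\left(\theta\cdot[b^k]_+,\ \theta\cdot[-b^k]_+\right).
\end{equation}
Replacing $\theta_k$ with this number is an involution of $\Theta$. By induction along the mutation sequence, $\theta\mapsto\theta_t=(\deg X_{j;t})_{j\leq m}$ is a bijection of $\Theta$. Since $\theta_t\in\Theta$, different monomials of $\T_t$ have different degrees. Hence $\deg Y$ is the maximum of $\theta_t\cdot a$ over the exponents $a$ of $Y$ in $\T_t$.

The degrees of classical cluster variables obey the same recursion (\ref{eqn:tropical}). So (ii) and (\ref{eqn:separation}) give $\deg Y\leq\deg x_{l;t}=\theta_t\cdot\ep_l$. Every exponent $a$ of $Y$ in $\T_t$ thus satisfies $\theta_t\cdot(a-\ep_l)\leq0$ for a dense set of vectors $\theta_t$, which forces $a=\ep_l$.

We have shown $Y=cX_{l;t}$ with $c\in\Z[v^{\pm1}]$. By (i), $c$ is a unit, and $c^{-1}$ is a coefficient of $X_{l;t}$. Invariance under $v\mapsto v^{-1}$ leaves $c=\pm1$. The sign is $+$, because $Y$ and the subtraction-free expression $x_{l;t}$ are both positive at $v=x_1=\ldots=x_m=1$.
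\end{proof}

\section{Cyclic unfoldings}

\subsection{Lifts of an exchange matrix}
Let $N$ be a common multiple of $d_1,\ldots,d_n$, and let $\mu_N\subset\C^*$ be the group of $N$th roots of unity. The convolution of two functions on $\mu_N$ is $(f*f')(\gamma)=\sum_{\delta\in\mu_N}f(\delta)f'(\gamma/\delta)$.

\begin{definition}
A {\em lift} of $B$ is a family of functions $\beta_{ij}:\mu_N\to\Z$, $i,j\in I$, such that
\begin{itemize}
\item $\beta_{ji}(\gamma)=-\beta_{ij}(\gamma^{-1})$;
\item $\beta_{ij}$ is invariant under multiplication by $\mu_{d_i}$ and by $\mu_{d_j}$;
\item $\sum_\gamma\beta_{ij}(\gamma)=\omega_{ij}$.
\end{itemize}
The lift is {\em coherent} if no $\beta_{ij}$ takes both a positive and a negative value.
\end{definition}

A coherent lift has $\beta_{ii}=0$. Its mutation at $k$ is defined by $\beta'_{ij}=-\beta_{ij}$ if $k\in\{i,j\}$, and otherwise by
\begin{equation}\label{eqn:mutlift}
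\beta'_{ij}=\beta_{ij}+\frac1{d_k}\Big([\beta_{ik}]_+*[\beta_{kj}]_+-[-\beta_{ik}]_+*[-\beta_{kj}]_+\Big).
\end{equation}
The values are integers by $\mu_{d_k}$-invariance. Summing over $\mu_N$ and using coherence, we see that $\beta'$ is a lift of the mutated matrix. If $\beta'$ is coherent, then its mutation at $k$ is $\beta$.

\begin{definition}\label{def:unfolding}
A {\em cyclic unfolding} of $B$ is a coherent lift that remains coherent along every sequence of mutations.
\end{definition}

Having a cyclic unfolding is thus a property of the mutation class of $B$.

\subsection{The unfolded quiver}
A lift defines a skew-symmetric matrix $\hat B$ on the index set $\hat I=\{(i,\xi): i\in I,\ \xi\in\mu_{N/d_i}\}$ by
\[
\hat b_{(i,\gamma^{d_i}),(j,\delta^{d_j})}=\beta_{ij}(\gamma/\delta)\qquad(\gamma,\delta\in\mu_N).
\]
It is invariant under the action $\gamma\cdot(i,\xi)=(i,\gamma^{d_i}\xi)$ of $\mu_N$, and $\sum_\xi\hat b_{(i,\xi),(j,\eta)}=b_{ij}$. For a coherent lift the mutations of $\hat B$ at the vertices of the orbit over $k$ commute, and their composition is (\ref{eqn:mutlift}).

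\begin{remark}
Definition \ref{def:unfolding} is therefore the usual notion of folding \cite{Du, De} for a cyclic group, with $d_i$ the order of a stabilizer. The normalization of the symmetrizer does not matter. We may multiply $N$ and all $d_i$ by a positive integer $c$, by letting $\mu_{cN}$ act through $\mu_N$. We may also multiply $\Lambda$ by $c$, which amounts to the substitution $v\mapsto v^c$.
\end{remark}

Let $\pi:\R^{\hat I}\to\R^I$ be the map that adds up the coordinates in each orbit. We include a proof of the following standard consequence of folding.

\begin{lemma}\label{lem:folding}
Let $\beta$ be a cyclic unfolding, and let $g$, $F$ belong to a cluster variable of $B$. Then $\hat B$ has a cluster variable whose $g$-vector and $F$-polynomial satisfy $\pi(\hat g)=g$ and $\pi(\Newt(\hat F))=\Newt(F)$.
\end{lemma}

\begin{proof}
Give both $B$ and $\hat B$ principal coefficients, and imitate each mutation of $B$ by the mutations of $\hat B$ along the corresponding orbit. At each stage, in a fixed column of the extended matrix of $\hat B$, the entries in one orbit of rows do not have opposite signs. For mutable rows this is coherence. For frozen rows it is the sign-coherence of $c$-vectors, which follows from \cite[Theorem 1.7]{DWZ} and \cite[Proposition 5.6]{FZ}.

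So summation over an orbit of rows commutes with $[\ \cdot\ ]_+$. By induction, these sums give the columns of the extended matrix of $B$, and the substitution $x_{(i,\xi)}\mapsto x_i$, $y_{(i,\xi)}\mapsto y_i$ takes exchange relations to exchange relations. Hence it takes some cluster variable of $\hat B$ to the given one. Comparing the separation formulas, we get $\pi(\hat g)=g$, and we see that $F$ is the specialization of $\hat F$. No terms cancel, since $\hat F$ has non-negative coefficients \cite{LS2}.
\end{proof}

\section{Shuffle modules}\label{sec:shuffle}

In this section $\beta$ is a coherent lift of $B$, and $a_{ij}=[\omega_{ij}]_+$.

\subsection{The kernels}
Our variables have colors in $I$, and a variable of color $i$ has degree $d_i$. Define $\zeta_{ii}(x,y)=1/(y-x)$, and for $i\ne j$ define $\zeta_{ij}$ by
\begin{equation}\label{eqn:kernel}
\zeta_{ij}(\sigma^{d_i},\rho^{d_j})=\prod_{\gamma\in\mu_N}(\gamma\rho-\sigma)^{[\beta_{ij}(\gamma)]_+}.
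\end{equation}
The right hand side has degree $a_{ij}$, a multiple of $d_i$. It does not change if $\sigma$ is multiplied by an element of $\mu_{d_i}$, or $\rho$ by an element of $\mu_{d_j}$. So $\zeta_{ij}$ is a well defined homogeneous polynomial of degree $a_{ij}$. Its leading coefficient in either variable is a non-zero constant. We write $\zeta(x,y)$ for $\zeta_{ij}(x,y)$ when $x$ has color $i$ and $y$ has color $j$.

\subsection{Raising and lowering operators}
For $e\in\N^I$ let $R_e$ be the ring of complex polynomials in a set $\bx$ of variables, $e_i$ of them of color $i$, that are symmetric within each color. Put $R_e=0$ if $e$ has a negative coordinate. Fix non-zero rational functions $\psi_i\in\C(z)$, $i\in I$. The symbol $\oint_z$ means the coefficient of $z^{-1}$ in the expansion at $z=\infty$.

\begin{definition}
For $k\in I$ and $r\geq0$ define $E^+_{k,r}:R_e\to R_{e+\ep_k}$ and $E^-_{k,r}:R_{e+\ep_k}\to R_e$ by
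\begin{align*}
(E^+_{k,r}f)(\bx)&=\sum_{y\in\bx\text{ of color }k}y^r\,f(\bx\setminus y)\prod_{x\in\bx\setminus y}\zeta(y,x),\\
(E^-_{k,r}f)(\bx)&=\oint_z\frac{z^r\,\psi_k(z)\,f(\bx\cup z)}{\prod_{x\in\bx}\zeta(x,z)},
\end{align*}
where $z$ has color $k$.
\end{definition}

The first expression is a polynomial because it is symmetric and has at most simple poles on the diagonals. The second is a polynomial because the kernels have constant leading coefficients. Set
\[
\Psi_k(z)=\psi_k(z)\prod_{x\in\bx\text{ not of color }k}\frac{\zeta(z,x)}{\zeta(x,z)},\qquad\qquad H_{k,r}=\oint_zz^r\Psi_k(z)\in R_e.
\]

\begin{lemma}\label{lem:relations}
On $R_e$ we have $E^\pm_{k,r}E^\pm_{k,s}=-E^\pm_{k,s}E^\pm_{k,r}$ and
\begin{equation}\label{eqn:commutator}
E^-_{k,r}E^+_{j,s}-E^+_{j,s}E^-_{k,r}=\delta_{jk}(-1)^{e_k}H_{k,r+s}.
\end{equation}
\end{lemma}

\begin{proof}
In $E^\pm_{k,r}E^\pm_{k,s}f$ the two distinguished variables $z,z'$ occur through $z^r(z')^s$, through $\zeta_{kk}(z,z')^{\pm1}$, and through factors that are symmetric in $z,z'$. In the case of $E^-$ the order of the two expansions is irrelevant, since no denominator involves both variables. As $\zeta_{kk}$ is antisymmetric, the first claim follows.

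In $E^-_{k,r}E^+_{j,s}f$ consider first the terms with $y\ne z$. The factor $\zeta(y,z)$ cancels between the numerator and the denominator, and these terms add up to $E^+_{j,s}E^-_{k,r}f$. A term with $y=z$ exists only if $j=k$, and it equals
\[
f(\bx)\oint_zz^{r+s}\psi_k(z)\prod_{x\in\bx}\frac{\zeta(z,x)}{\zeta(x,z)}.
\]
Each $x$ of color $k$ contributes a factor $-1$ to this product.
\end{proof}

\subsection{The module}
Let $\bi=(i_1,\ldots,i_\ell)$ and $\bj=(j_1,\ldots,j_\ell)$ be words of content $e$; that is, each letter $i$ occurs $e_i$ times. Iterating the definitions we get
\begin{align}
E^+_{i_\ell,r_\ell}\cdots E^+_{i_1,r_1}1&=\Sym\Big(\prod_ax_a^{r_a}\prod_{a<b}\zeta(x_b,x_a)\Big),\label{eqn:up}\\
E^-_{j_1,s_1}\cdots E^-_{j_\ell,s_\ell}f&=\oint_{x_1}\cdots\oint_{x_\ell}\frac{f\cdot\prod_ax_a^{s_a}\psi_{j_a}(x_a)}{\prod_{a<b}\zeta(x_a,x_b)}\in\C.\label{eqn:down}
\end{align}
Here $x_a$ has color $i_a$ in the first line and color $j_a$ in the second, and $\Sym$ is the sum over the color-preserving permutations. The value of a functional (\ref{eqn:down}) on a polynomial (\ref{eqn:up}) will be called a {\em matrix coefficient of content $e$}.

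Let $\A_e\subset R_e$ be the span of the polynomials (\ref{eqn:up}), and let $\K_e\subset R_e$ be the common kernel of the functionals (\ref{eqn:down}). The exponents $r_a$, $s_a$ are arbitrary, so both are ideals of $R_e$. Define
\[
L_e=\A_e/(\A_e\cap\K_e).
\]
Then $L_0=\C$, and $L_e=0$ if and only if all matrix coefficients of content $e$ vanish.

\begin{lemma}
The operators $E^\pm_{k,r}$ act on $\bigoplus_eL_e$.
\end{lemma}

\begin{proof}
By definition $E^+$ preserves $\A=\bigoplus\A_e$ and $E^-$ preserves $\K=\bigoplus\K_e$. Relation (\ref{eqn:commutator}) and induction on $|e|=\sum e_i$ show that $E^-$ preserves $\A$. Now let $f\in\K_e$. To see that $E^+_{j,s}f\in\K$ it is enough to check that $E^-_{k,r}E^+_{j,s}f\in\K$ for all $k,r$. This follows again from (\ref{eqn:commutator}) and induction on $|e|$, starting with $\K_0=0$.
\end{proof}

\subsection{Grading and divisibility}
For $g\in\Z^I$ let $L(g)_e$ be the space $L_e$ obtained from $\psi_i(z)=z^{g_i}$. In this case all the operators are homogeneous. Consider the Euler form
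\[
\chi(e,e')=\sum_id_ie_ie'_i-\sum_{i,j}a_{ij}e_ie'_j,
\]
and define the {\em weight} of a homogeneous $f\in R_e$ to be
\[
2\deg f+\chi(e,e)+\sum_id_ig_ie_i.
\]
The operator $E^+_{k,r}$ on $R_e$ has degree $d_kr-\chi(\ep_k,e)$. The operator $E^-_{k,r}$ on $R_{e+\ep_k}$ has degree $d_k(r+1+g_k)+\chi(e,\ep_k)$. Since $\chi(e,\ep_k)-\chi(\ep_k,e)=d_k(Be)_k$, each of them changes the weight by
\begin{equation}\label{eqn:weight}
d_k\big(2r+1+(g+Be)_k\big).
\end{equation}
For fixed $e$ the degrees of the functionals (\ref{eqn:down}) are bounded below. So $\K_e$ contains all homogeneous polynomials of large degree, and $L(g)_e$ is finite dimensional. Let $\dim_vL(g)_e\in\N[v^{\pm1}]$ be its graded dimension with respect to weight.

\begin{proposition}\label{prop:divisible}
If $e_k=0$ and $p=-(g+Be)_k>0$, then
\[
\sum_{h\geq0}\dim_vL(g)_{e+h\ep_k}\,y^h\ \in\ P_{k,p}(y)\cdot\N[v^{\pm1}][[y]].
\]
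\end{proposition}

\begin{proof}
Let $V=\bigoplus_hV_h$, where $V_h=L(g)_{e+h\ep_k}$. The ring $R_e$ has no variables of color $k$, so it acts on $V$ and commutes with all $E^\pm_{k,r}$. The expansion of $\Psi_k(z)$ at infinity starts with $cz^{-p}$, for some $c\in\C^*$. Hence $H_{k,r}=0$ for $r<p-1$, and $H_{k,p-1}=c$. It follows that the matrix $(H_{k,r+s})_{0\leq r,s<p}$ has an inverse $(G_{rs})$ with homogeneous entries in $R_e$.

For $0\leq r<p$ define
\[
D_r=(-1)^h\sum_{s=0}^{p-1}G_{rs}E^-_{k,s}:V_{h+1}\to V_h.
\]
These operators are homogeneous. By Lemma \ref{lem:relations} they anticommute with each other, so do the $E^+_{k,s}$, and
\[
D_rE^+_{k,s}+E^+_{k,s}D_r=\delta_{rs}\qquad(0\leq r,s<p).
\]
Thus $V$ is a graded module over a split Clifford algebra. Consequently
\[
V\cong\textstyle\bigwedge(E^+_{k,0},\ldots,E^+_{k,p-1})\otimes\bigcap_r\ker D_r.
\]
By (\ref{eqn:weight}) the character of the exterior algebra is $P_{k,p}(y)$.
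\end{proof}

\subsection{Quantum cluster variables as characters}

\begin{theorem}\label{thm:main}
Let $\beta$ be a cyclic unfolding of $B$. For every quantum cluster variable, with $g$ and $\tilde g$ as in (\ref{eqn:separation}), we have
\[
X_{l;t}=\sum_{e\in\N^n}\dim_vL(g)_e\cdot X^{\tilde g+\tilde Be}.
\]
In particular, Conjecture \ref{con:pos} holds for every quantum cluster algebra whose exchange matrix has a cyclic unfolding.
\end{theorem}

The proof is in Section \ref{sec:proof}.

\begin{example}\label{ex:23}
Let $(d_1,d_2)=(2,3)$, $b_{12}=3$, $b_{21}=-2$. Take $N=6$ and $\beta_{12}=1$. Then $\zeta_{12}(x,y)=x^3-y^2$ and $\zeta_{21}=1$, so $\A_{(1,1)}=\C[x,y]$. Mutation at 2 and then at 1 produces the cluster variable with $g=(-1,0)$ and $F=1+y_1(1+y_2)^2$. For this $g$ the non-zero functionals of content $(1,1)$ have the form
\[
f\mapsto\oint_x\oint_y\frac{f\,x^ry^s}{x\,(x^3-y^2)}.
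\]
Hence $L(g)_{(1,1)}=\C[x,y]/(x,y^2)$. The basis elements $1$ and $y$ have weights $-3$ and $3$, so the coefficient $2$ of $F$ is quantized to $v^{-3}+v^3$.
\end{example}

\section{Vanishing of matrix coefficients for quivers}\label{sec:vanishing}

In this section $B$ is skew-symmetric and $N=d_1=\ldots=d_n=1$. Let $Q$ be the quiver with $a_{ij}$ arrows from $i$ to $j$. Then $\zeta_{ij}(x,y)=(y-x)^{a_{ij}}$ for $i\neq j$. We fix a cluster variable with $g$-vector $g$ and $F$-polynomial $F$, and we take $\psi_i=z^{g_i}$.

\subsection{The representation behind a cluster variable}\label{sec:DWZ}
Let $S_i$ be the one-dimensional representation at the vertex $i$. By \cite[Theorem 5.1]{DWZ} there are a formal potential $W$ on $Q$ and a finite dimensional nilpotent representation $M$ of $Q$, annihilated by the cyclic derivatives of $W$, with the following properties.
\begin{itemize}
\item The coefficient of $y^e$ in $F$ is the Euler characteristic of the variety $\Quot_e(M)$ of quotients of $M$ with dimension vector $e$.
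\item We have $g_i\geq\dim\Ext^1(M,S_i)-\dim\Hom(M,S_i)$, where extensions are taken among representations annihilated by the cyclic derivatives.
\end{itemize}
To compare with \cite{DWZ}, note that that paper uses the opposite quiver and subrepresentations of $M^*$. In its notation $g_i=\dim\ker\gamma_i-\dim M^*_i+\dim V_i$, where $V$ is the decoration. The kernel and the cokernel of the outgoing map $M^*_i\to\ker\gamma_i$ are $\Hom(S_i,M^*)$ and $\Ext^1(S_i,M^*)$, which gives the inequality above.

The next lemma is the uniqueness of Harder--Narasimhan submodules, cf.\ \cite{BKT, Fe}.

\begin{lemma}\label{lem:HN}
If $\Quot_e(M)$ is not empty, then $e\in\Newt(F)$.
\end{lemma}

\begin{proof}
We may assume that $e$ is a vertex of the convex hull of the dimension vectors of quotients of $M$. Let $M/K$ and $M/K'$ both have dimension vector $e$. The dimension vectors of $M/(K\cap K')$ and $M/(K+K')$ add up to $2e$, so both are equal to $e$, and $K=K'$. Hence $y^e$ has coefficient 1 in $F$.
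\end{proof}

Fix $e\neq0$, and an integer $R$ larger than $|e|$ and $\dim M$. Discard the terms of $W$ of length more than $R$. Let $J$ be the quotient of $\C Q$ by the cyclic derivatives of $W$ and the paths of length $R$. All extensions of $M$ by $S_i$ considered above are modules over the finite dimensional algebra $J$. Put
\[
\alpha_i=\dim\Hom(M,S_i),\qquad\qquad\alpha_i'=\alpha_i+g_i\geq\dim\Ext^1_J(M,S_i).
\]
Take a minimal projective presentation of $M$ over $J$, and add zero relations if necessary. We get a presentation with $\alpha_i$ generators and $\alpha'_i$ relations at the vertex $i$. We write each relation $\rho$ as a linear combination of paths of $Q$ applied to the generators.

\subsection{Framed representations and their flags}
A {\em framed representation} is a representation $U$ of $Q$, with no relations imposed, together with linear maps $\iota_i:\C^{\alpha_i}\to U_i$ whose images generate $U$. Those of dimension vector $e$ have a smooth quasi-projective fine moduli space $\M$, a free quotient of an open subset of a vector space by $\prod_i\GL_{e_i}$, see \cite{ER}. We denote its universal bundles by $U_i$, and evaluate elements of $R_e$ on their Chern roots.

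For a word $\bj$ of content $e$ let $Z_\bj$ be the variety of chains of surjections of framed representations
\[
U=U^\ell\to U^{\ell-1}\to\ldots\to U^0=0,\qquad\qquad\ker(U^a\to U^{a-1})\cong S_{j_a}.
\]
Let $x_a\in H^2(Z_\bj)$ be the first Chern class of the $a$th kernel, and let $\pi_\bj:Z_\bj\to\M$ be the map that remembers only $U$.

\begin{lemma}\label{lem:flags}
The variety $Z_\bj$ is smooth and projective, or empty. For every polynomial $f$ in $x_1,\ldots,x_\ell$ we have
\begin{align}
\int_{Z_\bj}f&=\oint_{x_1}\cdots\oint_{x_\ell}\frac{f}{\prod_ax_a^{\alpha_{j_a}}\prod_{a<b}\zeta(x_a,x_b)},\label{eqn:integral}\\
\pi_{\bj*}f&=\Sym\Big(f\prod_{a<b}\zeta(x_b,x_a)\Big).\label{eqn:push}
\end{align}
\end{lemma}

\begin{proof}
Let $k=j_\ell$ and $U'=U^{\ell-1}$. The framing and the arrows give a surjection
\[
\C^{\alpha_k}\oplus\bigoplus_i(U'_i)^{a_{ik}}\to U'_k.
\]
Call its kernel $K$. Since $Q$ has no loops, $U_k$ is a quotient of the same direct sum, and the arrows leaving $k$ factor through $U'_k$. So the choices of $U$ correspond to the one-dimensional quotients of $K$. Thus $Z_\bj$ is a projective bundle over the variety of the word $(j_1,\ldots,j_{\ell-1})$, and $x_\ell=c_1(\mathcal O(1))$. Push-forward along this bundle is $f\mapsto\oint_{x_\ell}f/\prod_\kappa(x_\ell-\kappa)$, where $\kappa$ runs through the Chern roots of $K$. The formula also holds if $K=0$, when both sides are zero. We have
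\[
\prod_\kappa(z-\kappa)=z^{\alpha_k}\prod_{a<\ell}\zeta(x_a,z),
\]
so (\ref{eqn:integral}) follows by induction on $\ell$.

Formula (\ref{eqn:push}) is the shuffle formula \cite[Theorem 2]{KS}. Indeed, consider the bundle over $\M$ of complete flags in all the $U_i$. Inside it $Z_\bj$ is defined by the condition that the arrows preserve the filtration. For fixed flags these are independent linear conditions on the arrows, so $Z_\bj$ is a transversal zero locus, of class $\prod_{a<b,\ j_a\neq j_b}\zeta(x_b,x_a)$. Push-forward from the flag bundle supplies the remaining factors and the symmetrization.
\end{proof}

\subsection{The vanishing statement}

\begin{proposition}\label{prop:vanishing}
If $e\notin\Newt(F)$, then all matrix coefficients of content $e$ are zero.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:HN}, $M$ has no quotient of dimension vector $e$; in particular $e\ne0$. Let $Y$ be the total space of the bundle $\bigoplus_i(U_i^*)^{\alpha'_i}$ over $\M$. A point of $Y$ is a triple $(U,\iota,p)$, where $p$ consists of a covector $p_\rho\in U_i^*$ for each relation $\rho$ at each vertex $i$. Let $\phi_\bj:Z_\bj\to Y$ be the composition of $\pi_\bj$ with the zero section.

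The normal bundle of the zero section has Euler class $\pm\prod_ax_a^{\alpha'_{j_a}}$, and $\alpha'_i-\alpha_i=g_i$. Comparing Lemma \ref{lem:flags} with (\ref{eqn:up}) and (\ref{eqn:down}), we find that every matrix coefficient has the form
\begin{equation}\label{eqn:intersection}
\pm\int_{Z_\bj}f'\cdot\phi_\bj^*\phi_{\bi*}f
\end{equation}
for some monomials $f$ and $f'$.

Consider the regular function
\[
\Phi(U,\iota,p)=\tr W(U)+\sum_\rho p_\rho(\rho(\iota))
\]
on $Y$. At a point in the image of $\phi_\bi$ or $\phi_\bj$ the representation $U$ is nilpotent and $p=0$, so $\Phi=0$. We claim that such a point is not critical for $\Phi$. Suppose it is. Differentiating along the arrows shows that the cyclic derivatives of $W$ annihilate $U$, so $U$ is a $J$-module. Differentiating along $p$ shows that its generators $\iota$ satisfy all the relations $\rho$. Then $U$ is a quotient of $M$, a contradiction.

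Let $Y^o\subset Y$ be the complement of the critical locus, and let $\nu:H\to Y^o$ be the inclusion of the smooth hypersurface $\{\Phi=0\}$. Both $\phi_\bi$ and $\phi_\bj$ factor through $H$, and their sources are compact, so (\ref{eqn:intersection}) can be computed in $Y^o$. The normal bundle of $H$ is trivialized by $d\Phi$. Hence $\nu^*\nu_*=0$, and (\ref{eqn:intersection}) vanishes.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We return to a skew-symmetrizable $B$ with a cyclic unfolding $\beta$. Let $g,F$ belong to $x_{l;t}$, and let $\hat g,\hat F$ be as in Lemma \ref{lem:folding}. We write $\hat\zeta$ for the kernels of the skew-symmetric matrix $\hat B$, as in Section \ref{sec:vanishing}.

\subsection{Localization at roots of unity}

\begin{proposition}\label{prop:support}
If $e\notin\Newt(F)$ then $L(g)_e=0$.
\end{proposition}

\begin{proof}
Consider the functions
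\[
\psi^\tau_i(z)=\prod_{\xi\in\mu_{N/d_i}}(z-\tau^{d_i}\xi)^{\hat g_{(i,\xi)}},
\]
where the parameter $\tau$ has degree 1. We have $\psi_i^0=z^{g_i}$. The expansion of $\psi^\tau_i$ at infinity is homogeneous and has coefficients in $\C[\tau]$. So each matrix coefficient for $\psi^\tau$ is a constant times a non-negative power of $\tau$. It is therefore enough to show that the matrix coefficients of content $e$ vanish at $\tau=1$. We will express them through matrix coefficients of $\hat B$.

Near a point $\xi\in\mu_{N/d_i}$ use the coordinate $u$ given by $x=\xi\exp(d_iu)$, and give $u$ the color $(i,\xi)\in\hat I$. Call a function a {\em unit} if it is holomorphic and non-zero at the origin. Then
\begin{align}
\psi^1_i(\xi\exp(d_iu))&=u^{\hat g_{(i,\xi)}}\cdot\text{unit},\label{eqn:psilocal}\\
\zeta_{ij}\big(\xi\exp(d_iu),\eta\exp(d_ju')\big)&=\hat\zeta_{(i,\xi),(j,\eta)}(u,u')\cdot\text{unit}.\label{eqn:zetalocal}
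\end{align}
For $i=j$ the second formula is immediate, since $\hat B$ has no arrows inside an orbit. For $i\ne j$ write $\xi=\gamma^{d_i}$ and $\eta=\delta^{d_j}$, and put $\sigma=\gamma\exp(u)$, $\rho=\delta\exp(u')$ in (\ref{eqn:kernel}). Only the factor indexed by $\gamma/\delta$ vanishes at the origin. It is $u'-u$ times a unit, and its exponent is $[\beta_{ij}(\gamma/\delta)]_+=[\hat b_{(i,\xi),(j,\eta)}]_+$.

Let $f$ be a polynomial of the form (\ref{eqn:up}). The expression (\ref{eqn:down}) is a contour integral over a torus $1\ll|x_1|\ll\ldots\ll|x_\ell|$. Choose small numbers $0<\lambda_1<\ldots<\lambda_\ell$. We move the contours one at a time, starting with $x_1$. Suppose that $x_1,\ldots,x_{b-1}$ already run over small circles $|u_a|=\lambda_a$ around roots of unity. The poles in $x_b$ caused by $x_{b+1},\ldots,x_\ell$ lie outside the contour of $x_b$. By (\ref{eqn:kernel}) all the other poles are at points $\xi\exp(d_{j_b}u)$, with $\xi\in\mu_{N/d_{j_b}}$ and $u\in\{0,u_1,\ldots,u_{b-1}\}$. So the contour of $x_b$ can be replaced with the union, over all $\xi$, of the circles $|u_b|=\lambda_b$.

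In the end the matrix coefficient becomes a finite sum, indexed by the words $\hat\bj$ in $\hat I$ that lie over $\bj$. By (\ref{eqn:psilocal}) and (\ref{eqn:zetalocal}) the term of $\hat\bj$ is
\begin{equation}\label{eqn:local}
\int_{|u_a|=\lambda_a}\frac{f\cdot h(u)\cdot\prod_au_a^{\hat g_{\hat\jmath_a}}}{\prod_{a<b}\hat\zeta(u_a,u_b)}\,du_1\cdots du_\ell,
\end{equation}
where $h$ is holomorphic near the origin. The content $\hat e$ of $\hat\bj$ satisfies $\pi(\hat e)=e$.

It remains to write $f$ in the coordinates $u$. The terms of (\ref{eqn:up}) correspond to the color-preserving ways of placing the variables at the positions of $\bi$. Now that the variables have colors in $\hat I$, each placement determines a word $\hat\bi$ over $\bi$, of content $\hat e$. Collecting the terms with the same $\hat\bi$, and using (\ref{eqn:zetalocal}), we get
\[
f=\sum_{\hat\bi}\Sym\Big(h_{\hat\bi}(u)\prod_{a<b}\hat\zeta(u_b,u_a)\Big).
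\]
In the summand of $\hat\bi$ the variables are colored by $\hat\bi$, the symmetrization preserves these colors, and $h_{\hat\bi}$ is holomorphic near the origin.

Expand $h$ and the $h_{\hat\bi}$ in Taylor series, which converge uniformly on the contour. Then (\ref{eqn:local}) becomes a linear combination of matrix coefficients of content $\hat e$ for $\hat B$ and $\hat g$. By Lemma \ref{lem:folding} we have $\hat e\notin\Newt(\hat F)$, so they all vanish by Proposition \ref{prop:vanishing}.
\end{proof}

\subsection{End of the proof}
Put $c_e=\dim_vL(g)_e$. Condition (i) of Proposition \ref{prop:recognize} holds because $L(g)_0=\C$ has weight 0. Condition (ii) is Proposition \ref{prop:support}. The series in Proposition \ref{prop:divisible} is then a polynomial. Its quotient by $P_{k,p}$ has non-negative coefficients, so it is a polynomial too. This is condition (iii), and the formula of Theorem \ref{thm:main} follows. Every matrix in the mutation class of $B$ has a cyclic unfolding, so the formula applies with any seed in the role of the initial one. \qed

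\begin{remark}\label{rem:path}
For a given $X_{l;t}$, the proof uses the coherence of the lift only along one mutation sequence from the initial seed to $t$.
\end{remark}

\section{Existence of cyclic unfoldings}

Let $N=\lcm(d_1,\ldots,d_n)$ and $N_{ij}=\gcd(N,\omega_{ij})$. Note that $N_{ij}$ is divisible by $d_i$ and by $d_j$. For $i<j$ distribute the integer $\omega_{ij}/N_{ij}$ as evenly as possible among the cosets of $\mu_{N_{ij}}$ in $\mu_N$. We obtain a function $\beta_{ij}:\mu_N\to\Z$ with sum $\omega_{ij}$ such that
\begin{equation}\label{eqn:balanced}
\beta_{ij}\text{ is }\mu_{N_{ij}}\text{-invariant},\qquad\qquad\max\beta_{ij}-\min\beta_{ij}\leq1.
\end{equation}
Together with $\beta_{ii}=0$ these functions determine a lift, which we call {\em balanced}. The second condition in (\ref{eqn:balanced}) implies that it is coherent. We now describe two situations in which a balanced lift is a cyclic unfolding.

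\subsection{Rank three}

\begin{theorem}\label{thm:lcm}
If $\lcm(N_{ik},N_{kj})=N$ for all distinct $i,j,k$, then every balanced lift of $B$ is a cyclic unfolding.
\end{theorem}

\begin{proof}
We keep the numbers $N_{ij}$ of the initial matrix, and show that (\ref{eqn:balanced}) and $\beta_{ii}=0$ are preserved by mutation at $k$. The diagonal functions stay zero by coherence. The functions with an index $k$ only change sign. For distinct $i,j,k$, each convolution in (\ref{eqn:mutlift}) is invariant under both $\mu_{N_{ik}}$ and $\mu_{N_{kj}}$. These subgroups generate $\mu_N$, so the convolution is constant. Hence $\beta'_{ij}-\beta_{ij}$ is constant, and (\ref{eqn:balanced}) holds for $\beta'_{ij}$.
\end{proof}

\begin{corollary}\label{cor:rank3}
Conjecture \ref{con:pos} holds for every quantum cluster algebra of rank at most three.
\end{corollary}

\begin{proof}
For $n\le2$ the hypothesis of Theorem \ref{thm:lcm} is empty. For $n=3$ the number $\lcm(N_{ik},N_{kj})$ is divisible by $d_1$, $d_2$ and $d_3$, so it equals $N$. Now apply Theorem \ref{thm:main}.
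\end{proof}

By freezing variables, the corollary also gives the positivity of any expansion, in any rank, that is obtained by mutating in at most three directions.

\begin{example}
Consider
\[
B=\begin{pmatrix}0&3&-5\\-2&0&5\\2&-3&0\end{pmatrix},\qquad(d_1,d_2,d_3)=(2,3,5),\qquad N=30.
\]
For $\beta_{12}$, $\beta_{23}$, $\beta_{31}$ we may take the indicator functions of $\mu_6$, $\mu_{15}$, $\mu_{10}$. Mutation at 2 adds the constant 1 to $\beta_{13}$, and so turns it into the indicator function of $\mu_{30}\setminus\mu_{10}$. The unfolded quiver has $15+10+6$ vertices. Up to sign, the non-constant polynomial kernels are
\[
\zeta_{12}=x^3-y^2,\qquad\zeta_{23}=x^5-y^3,\qquad\zeta_{31}=x^2-y^5.
\]
\end{example}

\subsection{Matrices with large entries}
Put $w_{ij}=|\omega_{ij}|$. We say that an oriented triangle $i\to k\to j\to i$ is {\em steep at $k$} if $w_{ik}w_{kj}\geq3d_kw_{ij}$.

\begin{theorem}\label{thm:large}
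Suppose that $w_{ij}\geq3N$ for all $i\neq j$, and that every oriented triangle of $B$ is steep at each of its vertices. Then every balanced lift of $B$ is a cyclic unfolding.
\end{theorem}

\begin{proof}
For $i\ne j$ write $\beta_{ij}=(1+\delta_{ij})\,\omega_{ij}/N$, so that $\delta_{ij}$ has sum zero. It is enough to consider mutation sequences in which consecutive directions differ. We claim that the following properties hold along such a sequence, where $r$ is the most recent direction.
\begin{enumerate}[(a)]
\item $w_{ij}\geq3N$ for all $i\ne j$.
\item $|\delta_{ij}|\leq1/3$ for all $i\neq j$.
\item Every oriented triangle is steep at each of its vertices other than $r$.
\item If $i\to r\to j$ then $j\to i$.
\end{enumerate}
Property (b) implies coherence, so the claim proves the theorem. At the start there is no $r$, and (b) holds because $|\beta_{ij}-\omega_{ij}/N|\leq1$.

Now mutate at $k\ne r$. Apart from signs, only the pairs $i,j$ with $i\to k\to j$ are affected. For such a pair put $P=w_{ik}w_{kj}/d_k$, so that $\omega'_{ij}=P+\omega_{ij}$. By (c) we have $\omega_{ij}\geq-P/3$. Together with (a) this gives
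\begin{equation}\label{eqn:growth}
\omega'_{ij}\geq\tfrac23P\geq2\max(w_{ik},w_{kj}).
\end{equation}
Thus (a) and (d) hold after the mutation. From (\ref{eqn:mutlift}) we get
\[
\omega'_{ij}\delta'_{ij}=\omega_{ij}\delta_{ij}+\frac PN\,\delta_{ik}*\delta_{kj},\qquad\text{hence}\qquad|\omega'_{ij}\delta'_{ij}|\leq\frac{w_{ij}}3+\frac P9\leq\frac{P+\omega_{ij}}3.
\]
The last inequality is clear if $\omega_{ij}>0$, and it follows from $w_{ij}\leq P/3$ otherwise. This proves (b).

It remains to check (c). By (a) and (\ref{eqn:growth}), the new oriented triangles through $k$ are steep at their two other vertices. By (a), every vertex other than $k$ lies in one of the sets $I_-=\{i:i\to k\}$, $I_+=\{j:k\to j\}$, defined before the mutation. After the mutation all arrows between these sets go from $I_-$ to $I_+$. So a new oriented triangle avoiding $k$ lies inside one of the two sets, and it is unchanged.

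We only need to see that such a triangle does not contain $r$. Suppose it is $i\to r\to j\to i$. If $k\to r$ then (d) gives $j\to k$, and if $r\to k$ then (d) gives $k\to i$. In both cases the triangle meets $I_-$ as well as $I_+$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:generic}
Fix $n$ and $d_1,\ldots,d_n$. Among the exchange matrices with this symmetrizer and with all $|b_{ij}|\leq T$, all but a proportion $O(T^{-1/2})$ have a cyclic unfolding. For each of these, Conjecture \ref{con:pos} holds for every choice of $\tilde B$ and $\Lambda$ satisfying (\ref{eqn:compatible}).
\end{corollary}

\begin{proof}
The numbers $\omega_{ij}$, $i<j$, vary independently over the multiples of $\lcm(d_i,d_j)$ of absolute value at most $T\min(d_i,d_j)\le NT$. The hypotheses of Theorem \ref{thm:large} hold as soon as all $w_{ij}\geq3N\sqrt T$. For each pair $i<j$ this inequality fails in a proportion $O(T^{-1/2})$ of the cases.
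\end{proof}

\section{Future directions}\label{sec:future}

\subsection{Matrices without a cyclic unfolding}
Let $(d_1,d_2,d_3,d_4)=(1,2,1,3)$ and
\[
\omega_{12}=\omega_{23}=2,\qquad\omega_{34}=\omega_{41}=3,\qquad\omega_{13}=\omega_{24}=0.
\]
Matrices of this shape are considered in \cite{LZ}. Take any coherent lift, for any $N$, and mutate at 2 and at 4. Then $\beta_{13}$ becomes the indicator function of a coset of $\mu_2$ minus that of a coset of $\mu_3$. Neither coset contains the other, so coherence is lost. For this matrix we obtain positivity only along the mutation sequences allowed by Remark \ref{rem:path}. A proof of Conjecture \ref{con:pos} in general, or a counterexample, will have to deal with cancellations of this kind.

\subsection{Other highest weights}
The module $L(g)$ exists for every $g\in\Z^n$. Its character always has non-negative coefficients and satisfies Proposition \ref{prop:divisible}, although it may be an infinite series. In view of the negative coefficients found in \cite{LLRZ}, these characters cannot always be quantum greedy elements. We leave open whether they form a mutation invariant basis, and how they are related to the quantum theta functions of \cite{DM} when $B$ is skew-symmetric.

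\end{document}
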